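\documentclass{lmcs}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newcommand{\defemph}[1]{\emph{\textbf{#1}}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\effAA}{\mathbb{A}'}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathfrak{E}}
\newcommand{\WW}{\mathfrak{W}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Ar}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tleq}{\leq_{\mathsf{T}}}
\newcommand{\nTleq}{\not\leq_{\mathsf{T}}}
\newcommand{\Tequiv}{\equiv_{\mathsf{T}}}
\newcommand{\lthen}{\Rightarrow}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\such}{\mid}
\newcommand{\pow}[1]{\mathcal{P}(#1)}
\newcommand{\support}[1]{\|#1\|}
\newcommand{\res}{{\restriction}}

\title[Rigidity of instance degrees and Weihrauch degrees]{Rigidity of instance degrees and Weihrauch degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

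\begin{document}

\begin{abstract}
  Bauer described the instance degrees of Kleene-Vesley realizability as extended Weihrauch degrees, and identified the ordinary Weihrauch degrees and the Medvedev degrees among them. We show that the whole description can be recovered from the order alone. The extended Weihrauch lattice is biinterpretable without parameters with fourth-order arithmetic, and the Weihrauch and Medvedev lattices with third-order arithmetic. Thus all three lattices are rigid, and a relation on one of them is first-order definable precisely when it is definable in the corresponding arithmetic. In particular, the ordinary degrees are definable among the extended ones. Product, composition, parallelization and the totalizing jump are definable in the Weihrauch lattice, which answers questions of Pauly and of Andrews, Lempp, Marcone, Miller and Valenti.

  The results hold over every countable Turing ideal, and each of the three lattices determines the ideal. Rigidity fails for general partial combinatory algebras.
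\end{abstract}

\maketitle

\section{Introduction}%
\label{sec:introduction}

Statements about degrees are usually phrased in terms of their representatives. For example, in Kleene-Vesley realizability the limited principle of omniscience $\mathsf{LPO}$ and weak excluded middle $\mathsf{WLEM}$ both ask for one bit. The name of an instance of $\mathsf{LPO}$ determines the bit, whereas the name of an instance of $\mathsf{WLEM}$ does not: the former predicate is \emph{modest} and the latter is not. Bauer~\cite{bauer} proved that the instance degrees form a Heyting algebra, represented them in realizability models by extended Weihrauch predicates, and showed that the ordinary Weihrauch degrees are those with a $\lnot\lnot$-dense modest representative. Can we tell from the order which degrees these are, or which degree is that of $\mathsf{LPO}$? We shall see that the order determines this, and everything else that arithmetic can say about the degrees.

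Let $\AA = \NN^\NN$ be Kleene's second partial combinatory algebra (pca). Let $\effAA \subseteq \AA$ be a countable Turing ideal, i.e., a non-empty countable set closed under joins and downwards under Turing reducibility. It is an elementary sub-pca, and the ideal of computable sequences gives Kleene-Vesley realizability. The pair $(\AA, \effAA)$ determines three lattices
\begin{equation*}
  \MM \subseteq \WW \subseteq \EE,
\end{equation*}
namely the truth values (the Medvedev lattice turned upside down), the ordinary Weihrauch degrees, and the extended Weihrauch degrees. Write $\Ar_3$ for the standard model of third-order arithmetic, with sorts $\NN$, $\AA$ and $\pow{\AA}$, and $\Ar_4$ for its extension by the sort $\pow{\pow{\AA}}$. The following notion is due to Slaman and Woodin~\cite{sw05}.

\begin{defi}
  Let $L$ be a degree structure whose representatives and reducibility are definable in a structure~$\Ar$. We say that $L$ is \defemph{biinterpretable} with~$\Ar$ when $\Ar$ has an interpretation in $(L, {\leq})$ for which the relation ``$\vec{c}$ codes a representative of the degree~$d$'' is first-order definable in $(L, {\leq})$. No parameters are allowed, either in the interpretation or in the definition.
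\end{defi}

\begin{thm}%
  \label{thm:main}
  For every countable Turing ideal $\effAA$, the lattice $\EE$ is biinterpretable with $(\Ar_4, \effAA)$, and the lattices $\WW$ and $\MM$ are biinterpretable with $(\Ar_3, \effAA)$. The formulas involved do not depend on~$\effAA$.
\end{thm}

\begin{cor}%
  \label{cor:main}
  Let $L$ be one of $\EE$, $\WW$, $\MM$.
  \begin{enumerate}
  \item The only automorphism of $L$ is the identity.
  \item Different countable Turing ideals give non-isomorphic lattices~$L$.
  \item A relation on $L$ is first-order definable in $(L, {\leq})$ if, and only if, the corresponding relation on representatives is definable in $(\Ar_4, \effAA)$ for $\EE$, and in $(\Ar_3, \effAA)$ for $\WW$ and~$\MM$.
  \item In Kleene-Vesley realizability the first-order theory of $\EE$ is computably isomorphic to true fourth-order arithmetic.
  \end{enumerate}
\end{cor}

The closest earlier results concern the computable ideal. Dyment~\cite{dyment} defined the Turing degrees in~$\MM$. Lewis, Nies and Sorbi~\cite{lns} and Shafer~\cite{shafer} showed that the theory of $\MM$ is computably isomorphic to third-order arithmetic. Lempp, Miller, Pauly, Soskova and Valenti~\cite{lmpsv} defined the degree of the identity in~$\WW$ and deduced the same for the theory of~$\WW$. These results do not connect a degree with a code of its representative. Recently OpenAI~\cite{openai} proved that the Turing degrees are rigid, and hence biinterpretable with second-order arithmetic. It follows that automorphisms of $\MM$ and $\WW$ fix the Turing degrees, which account for $2^{\aleph_0}$ of their $2^{2^{\aleph_0}}$ elements. Our proof does not depend on that theorem or on the other results just listed. Borrowed ideas are credited where they are used.

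\subsubsection*{Overview}

We work in classical mathematics with choice. In \autoref{sec:predicates} we fix notation and prove a criterion for definability of a degree. In \autoref{sec:truth-values} we locate $\MM$ in the larger lattices and prove \autoref{thm:main} for~$\MM$. In \autoref{sec:weihrauch} we pass from truth values to all predicates. We end with examples (\autoref{sec:examples}), including a realizability model whose instance degrees are not rigid.

\section{Predicates and their approximations}%
\label{sec:predicates}

\subsection{Notation}

We call the elements of $\AA$ \defemph{reals}. From now on ``computable'' means computable with an oracle from~$\effAA$, and $\Tleq$ and Turing degrees are understood accordingly. A \defemph{functional} is a partial computable map on reals. Functionals are the maps realized by elements of~$\effAA$, and there are countably many of them. We write $x \oplus y$ for the interleaving of two reals, $\sigma \cat x$ for concatenation, and $[\sigma]$ for the set of reals extending a finite string~$\sigma$. Every Turing degree is dense in~$\AA$, and so is every cone $C(w) = \set{z \such w \Tleq z}$. A sequence $(x_n)$ is \defemph{independent over~$q$} when $x_n \nTleq q \oplus x_m$ for all $n \neq m$. It is an \defemph{antichain} when this holds for computable~$q$.

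We identify an extended Weihrauch predicate $f : \AA \to \pow{\pow{\AA}}$, or just a \defemph{predicate}, with the set of its \defemph{instances} $(r, \theta)$, where $\theta \in f(r)$. We call $r$ the \defemph{name} and $\theta$ the \defemph{solution set} of the instance, and write $\support{f}$ for the set of names. The reducibility of~\cite{bauer} reads as follows: $f \leq g$ when there are functionals $\Phi, \Psi$ such that for every $(r, \theta) \in f$ there is $\xi$ with
\begin{equation*}
  (\Phi(r), \xi) \in g
  \qquad\text{and}\qquad
  \Psi(r, s) \in \theta \text{ for all } s \in \xi.
\end{equation*}
The degrees form the lattice $\EE$. The join $f \sqcup g$ is the union of $f$ and $g$ with names prefixed by $0$ and $1$, respectively. A predicate is \defemph{ordinary} when no two instances share a name (modesty) and no solution set is empty ($\lnot\lnot$-density). The degrees of ordinary predicates form~$\WW$.

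For $P, \theta \subseteq \AA$ the \defemph{rectangle} $[P, \theta]$ is the predicate $\set{(p, \theta) \such p \in P}$. We abbreviate
\begin{equation*}
  [r, \theta] = [\set{r}, \theta], \qquad
  T_P = [P, \AA], \qquad
  \theta^\star = [\AA, \theta], \qquad
  \one = T_\AA.
\end{equation*}
Write $P \vdash Q$ when some functional maps $P$ into $Q$. Then $T_P \leq T_Q$ and $Q^\star \leq P^\star$ are both equivalent to $P \vdash Q$. We have $f \sqcap \one \equiv T_{\support{f}}$, so the degrees of the $T_P$ form the principal ideal $\MM$ below~$\one$. We identify the \defemph{truth value} $P$ with~$T_P$. Meets and joins in $\MM$ are $P \land Q = \set{p \oplus q \such p \in P, q \in Q}$ and $P \lor Q = 0 \cat P \cup 1 \cat Q$. For a sequence of reals $r = (r_n)$ let
\begin{equation*}
  D(r) = \set{n \cat r_n \such n \in \NN}.
\end{equation*}

Throughout, $L$ is one of $\EE$, $\WW$, $\MM$. A \defemph{predicate of~$L$} is respectively any predicate, an ordinary one, or one of the form~$T_P$.

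\subsection{Category and search}

We shall make frequent use of the following standard facts.

\begin{lem}%
  \label{lem:category}
  \leavevmode
  \begin{enumerate}
  \item Suppose a comeagre subset of a countable product of non-empty countable discrete spaces is covered by countably many sets. Then one of them is dense in a basic open set.
  \item Let $\Theta$ be a functional and $\tau$ a string. For each $p \in P$ let $Z_p$ be a dense subset of $[\tau]$ on which $\Theta(p, {-})$ is defined. If each $\Theta(p, {-})$ is constant on $Z_p$, its value is uniformly computable from~$p$. If instead all the values lie in a set $D(r)$, then we can uniformly compute from $p$ a string $\rho \supseteq \tau$ such that $\Theta(p, {-})$ is constant on $Z_p \cap [\rho]$, together with that value.
  \item If $p \nTleq q$ then $p \nTleq q \oplus x$ for comeagre many~$x$. For every $q$, comeagre many sequences are independent over~$q$.
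  \end{enumerate}
\end{lem}

\begin{proof}
  The first claim is the Baire category theorem. For the second, to compute a digit of a constant value, search for an extension of $\tau$ on which the computation of that digit converges. The answer is right by density. In the case of $D(r)$ let $\rho$ be the string found for the first digit, which determines the others. By the second claim, if $p \nTleq q$ then each functional maps $q \oplus x$ to $p$ only for a nowhere dense set of~$x$. Finally, each equation $x_n = \Theta(q \oplus x_m)$ defines a nowhere dense set because $\Theta$ is continuous.
\end{proof}

Thus, when a reduction exists for comeagre many values of a parameter, a single reduction works for a set of values which is dense in some~$[\tau]$. We invoke this with the words ``by category'', and the second claim with the words ``by search''.

\subsection{Discrete predicates}

A predicate is \defemph{discrete} when it has the form $\set{(n \cat r_n, \theta_n) \such n \in \NN}$. It is a \defemph{sample} of $f$ when each $(r_n, \theta_n)$ is an instance of~$f$, in which case it reduces to~$f$.

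\begin{lem}%
  \label{lem:samples}
  If $f \not\leq g$ then $t \not\leq g$ for some sample $t$ of~$f$. Hence every predicate of $L$ is the supremum in $L$ of its samples.
\end{lem}

\begin{proof}
  List the pairs of functionals as $(\Phi_n, \Psi_n)$. The functionals $\Phi_n(n \cat {-})$ and $\Psi_n(n \cat {-}, {-})$ do not reduce $f$ to $g$, so they fail on some instance $(r_n, \theta_n)$. Then $(\Phi_n, \Psi_n)$ fails on the $n$-th instance of the resulting sample.
\end{proof}

\subsection{A criterion for definability}

Let $I \subseteq \AA$ be closed downwards under $\Tleq$, and let $f \res I$ consist of the instances of $f$ whose names are in~$I$. A functional cannot lead out of $I$, so $f \leq g$ implies $f \res I \leq g \res I$.

\begin{lem}%
  \label{lem:local}
  Let $u$ and $Y$ be predicates of $L$ with $\support{u} \subseteq I$. If $u$ is the supremum in $L$ of a set $H$, and $h \res I \leq Y$ for all $h \in H$, then $u \leq Y$.
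\end{lem}

\begin{proof}
  Regard each $\ell \in \effAA$ as a pair of realizers of functionals $\Phi_\ell, \Psi_\ell$. Define a predicate $G$ with names of the form $(\ell \oplus \ell') \oplus q$, where $\ell, \ell' \in \effAA$. If $q \in I$, the solution sets at this name are the images $\Psi_\ell(q, \xi)$ of those $\xi$ for which $(\Phi_\ell(q), \xi) \in Y$ and $\Psi_\ell(q, {-})$ is defined on all of~$\xi$. If $q \notin I$, they are given in the same way by $\ell'$ and $u$ in place of $\ell$ and~$Y$. Clearly $G \res I \leq Y$, and $G$ is ordinary if $u$ and $Y$ are.

  If $\ell$ witnesses $h \res I \leq Y$ and $\ell'$ witnesses $h \leq u$, then $q \mapsto (\ell \oplus \ell') \oplus q$ and the identity on solutions reduce $h$ to~$G$. So $G$, or $G \sqcap \one$ when $L = \MM$, is an upper bound of $H$ in~$L$. Therefore $u \leq G$, and $u = u \res I \leq G \res I \leq Y$.
\end{proof}

\begin{lem}%
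  \label{lem:criterion}
  Let $u$ be a predicate of $L$ with $\support{u} \subseteq I$, and let $\cA \subseteq L$ contain its degree. For each predicate $X$ of $L$ let a set $\cJ(X) \subseteq L$ be given. Say that $X$ \defemph{generates} a degree $d$ when $d$ is the supremum of $\set{h \in \cJ(X) \such h \leq d}$. Suppose that:
  \begin{enumerate}[(a)]
  \item every $X$ whose degree is in $\cA$ generates its own degree, and
  \item if $u \not\leq X$ then there is a predicate $Y$ of $L$ such that $u \not\leq Y$ and $h \res I \leq Y$ for all $h \in \cJ(X)$.
  \end{enumerate}
  Then the degree of $u$ is the least $d \in \cA$ such that $u \leq X$ for every $X$ which generates~$d$.
\end{lem}

\begin{proof}
  The degree of $u$ has the property by (b) and \autoref{lem:local}. If $d \in \cA$ has it, then by (a) we may take for $X$ a representative of~$d$, and so $u \leq d$.
\end{proof}

The point is that the condition $u \leq X$ compares two predicates, and so is a statement of arithmetic. We can express it without knowing which elements of $L$ they represent.

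\section{Recovering the truth values}%
\label{sec:truth-values}

We interpret arithmetic in $L$ one sort at a time. \defemph{Definable} means definable in $(L, {\leq})$ by a formula without parameters and independent of $\effAA$, whose variables may also range over the sorts interpreted so far. A family of predicates indexed by these sorts is \defemph{recoverable} when the map taking an index to the degree of its predicate is definable.

\subsection{Single instances}

A degree is a \defemph{strong minimal cover} when there is a greatest degree strictly below it. The next proposition is due to~\cite{dyment} for $\MM$ and to~\cite{lmpsv} for~$\WW$, over the computable ideal. Our proof adapts the arguments of~\cite{lmpsv}.

\begin{prop}%
  \label{prop:covers}
  The strong minimal covers in $\EE$ are the degrees of the single instances $[r, \theta]$. In $\WW$ and $\MM$ they are the degrees of the $T_{\set{r}}$.
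\end{prop}

\begin{proof}
  Let $a = [r, \theta]$, and let $m$ consist of all instances $(r', \theta')$ with $a \not\leq [r', \theta']$. Then $a \not\leq g$ holds precisely when $g \subseteq m$, so $a \sqcap m$ is the greatest degree of $\EE$ strictly below~$a$. For $a = T_{\set{r}}$ it belongs to $\MM$.

  Conversely, let $b$ be the greatest degree of $L$ strictly below~$a$. By \autoref{lem:samples} we may assume $a = \set{(n \cat r_n, \theta_n) \such n \in \NN}$. For $x \in \AA$ the predicate $a_x = \set{(n \cat x(n) \cat r_n, \theta_n) \such n \in \NN}$ reduces to $a$, so $a_x \leq b$ or $a \leq a_x$. By category, one pair of functionals witnesses the same alternative for a set of $x$ dense in some~$[\tau]$. In the first case it also witnesses $a_x \leq b$ for $x = \tau \cat 0 \cat 0 \cdots$, because each instance depends on only one digit of~$x$. This gives $a \leq b$, which is false. In the second case it can only produce names with $n < |\tau|$. Then $a$ is the join of finitely many $[r_n, \theta_n]$. They are not all below $b$, so $a$ is equivalent to one of them, say $[r, \theta]$. This settles $\EE$ and~$\MM$.

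  For $\WW$ it remains to show that $r$ computes an element of~$\theta$. If it does not, then for every $x$ the predicate $\set{(n \cat r, \theta \lor (x(n) \cat \AA)) \such n \in \NN}$ is strictly below $a$, hence below~$b$. The same reduction works for two reals $x, x'$ that differ at some~$n$. As $b$ is modest, it uses the same instance of $b$ for $n \cat r$ in both cases, and so maps its solutions into $0 \cat \theta$. Hence $a \leq b$, a contradiction.
\end{proof}

\begin{prop}%
  \label{prop:one}
  The degree $\one$ is definable in $L$, and therefore so is~$\MM$.
\end{prop}

\begin{proof}
  In $\WW$ and $\MM$ it is the greatest strong minimal cover. In $\EE$ consider the definable poset $\mathcal{S}$ of degrees of single instances, in which
  \begin{equation*}
    [x, \theta] \leq [z, \xi] \iff z \Tleq x \text{ and } \set{x} \land \xi \vdash \theta.
  \end{equation*}
  We claim that $\one$ is the only $a \in \mathcal{S}$ for which there is $b \in \mathcal{S}$ such that, within $\mathcal{S}$, the degree $b$ is the least strictly above $a$, and $a$ is the greatest strictly below~$b$.

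  For $a = \one$ take $b = (\AA \setminus \effAA)^\star$. An element of $\mathcal{S}$ strictly above $\one$ has the form $\xi^\star$ with $\xi \subseteq \AA \setminus \effAA$, so it is above~$b$. Suppose $[z, \xi] < b$. If $z$ is computable then $\one \leq [z, \xi]$, hence $[z, \xi] \equiv \one$ by what was just shown. Otherwise $z$ is itself a solution of $b$, so it computes an element of $\xi$ and $[z, \xi] \leq \one$.

  Conversely, let $a = [z, \xi]$ and $b = [x, \theta]$ be such a pair. Then $x \Tleq z$. Every $y$ strictly above $x$ in Turing degree satisfies $[y, \theta] < b$, hence $[y, \theta] \leq a$ and $z \Tleq y$. By \autoref{lem:category}(3) we get $z \Tequiv x$. If $x$ were not computable we would have $a < \xi^\star$, hence $b \leq \xi^\star$ and $\set{x} \land \xi \vdash \theta$, which gives $b \leq a$. Therefore $a \equiv \xi^\star$ and $b \equiv \theta^\star$. Minimality of $b$ now says that $\theta$ is the greatest truth value strictly below $\xi$, so $\xi \equiv \set{p}$ for some $p$ by \autoref{prop:covers}. If $p$ were not computable we would have $[p, \theta] < b$, hence $[p, \theta] \leq a$ and $\set{p} \vdash \theta$, which again gives $b \leq a$. So $p$ is computable and $a \equiv \one$.
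\end{proof}

For the rest of this section we work in $\MM$. By \autoref{prop:covers} the Turing degrees are definable there as the degrees of singletons, with the order reversed.

\subsection{Second-order arithmetic}

The following reduction of countable relations to antichains is that of Slaman and Woodin~\cite{sw86}. In $\MM$ the antichains themselves are easy to code, cf.~\cite{lns,shafer}.

\begin{prop}%
  \label{prop:coding}
  The sorts $\NN$ and $\AA$, and the sort of sequences of Turing degrees, are interpretable in $\MM$ together with arithmetic and evaluation.
\end{prop}

\begin{proof}
  Let a truth value $P$ code the set of minimal Turing degrees of reals $x$ with $\set{x} \vdash P$. Every antichain of degrees is coded by a set of its representatives.

  Let $R$ be a countable set of $m$-tuples $(d_{i,1}, \ldots, d_{i,m})$ of Turing degrees, all of them below~$a$. By \autoref{lem:category}(3) there is a sequence $(g_i)$, independent over $a$, such that each $d_{i,l}$ is the greatest lower bound of $a$ and $d_{i,l} \oplus g_i$. The sets $G = \set{g_i}_i$ and $H_l = \set{d_{i,l} \oplus g_i}_i$ are antichains. A tuple $(d_1, \ldots, d_m)$ is in $R$ precisely when there is $g \in G$ such that each $d_l$ is the greatest lower bound of $a$ and some $h \in H_l$ with $g \Tleq h$. Thus a single formula codes a family of $m$-ary relations which includes all the countable ones.

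  A coded structure $(N, 0, \mathrm{succ}, +, \cdot)$ is isomorphic to $\NN$ precisely when it satisfies the successor axioms, the recursion equations, and induction for all coded subsets. We identify any two such structures along the unique coded isomorphism. Reals and sequences of degrees are then coded by their graphs, which are countable relations.
\end{proof}

\subsection{Tests}

Given a sequence of reals $y = (y_n)$ and $S \in 2^\NN$, define
\begin{equation*}
  K(y, S) = U_0 \lor U_1,
  \qquad
  U_i = \set{z \such S(n) = i \text{ for all $n$ with } z \Tleq y_n}.
\end{equation*}
Each $U_i$ is closed upwards under $\Tleq$. Any such set $U$ is the greatest truth value $P$ for which $\set{x} \vdash P$ implies $x \in U$. Hence the degree of $K(y, S)$ is definable from $S$ and the sequence of Turing degrees of the~$y_n$. Moreover, $P \vdash K(y, S)$ holds precisely when there is a computable map $\beta : P \to \set{0, 1}$ such that
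\begin{equation}%
  \label{eq:K}
  \beta(p) = S(n) \qquad\text{whenever $p \in P$ and $p \Tleq y_n$.}
\end{equation}
Indeed, the first digit of a reduction is such a map, and conversely $p \mapsto \beta(p) \cat p$ is a reduction.

We read a real $b$ as a list whose entries are blanks or pairs $(\sigma, i)$ of a string and a bit. Let $b\langle p \rangle$ be the bit in the first entry whose string is a prefix of~$p$. Call $b$ a \defemph{test on~$P$} when $b\langle p \rangle$ is defined for all $p \in P$. Given a partial computable bit-valued map $\beta$, we can compute from $r$ a list $b_r$ with $b_r\langle p \rangle = \beta(r, p)$. It follows from~\eqref{eq:K} that the Heyting implication is represented by
\begin{equation}%
  \label{eq:implication}
  (P \lthen K(y, S)) =
  \left\{\, b \oplus z \;\middle|\;
    \begin{aligned}
      &\text{$b$ is a test on $P$, and $b\langle p \rangle = S(n)$}\\
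      &\text{whenever $p \in P$ and $b \oplus z \oplus p \Tleq y_n$}
    \end{aligned}
  \,\right\}.
\end{equation}
Namely, evaluation of tests reduces the meet of this set and $P$ to $K(y, S)$, and if $\beta$ witnesses $R \land P \vdash K(y, S)$ then $r \mapsto b_r \oplus r$ maps $R$ into it. We always use this representative.

Say that a test $b$ on $P$ \defemph{has value $i$ below $x$} when $b\langle p \rangle = i$ for all $p \in P$ with $p \Tleq x$. Any finite prefix of such a test, continued by repeating the entry with the empty string and the bit $i$, is a \emph{computable} test on $P$ which has value $i$ below~$x$. We call it a \defemph{truncation} of~$b$.

\begin{defi}
  Write $y \oplus t$ for the sequence $(y_n \oplus t)_n$. A truth value $P$ is \defemph{stable for $(y, t)$} when for every $S \in 2^\NN$ we have $A_S \land B_S \vdash K(y, S)$, where
  \begin{equation*}
    A_S = (P \lthen K(y, S)), \qquad
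    A'_S = (P \lthen K(y \oplus t, S)), \qquad
    B_S = (A'_S \lthen K(y, S)).
  \end{equation*}
\end{defi}

Stability is a definable property of the degrees involved. Its purpose is to let us raise the Turing degree below which a test is correct.

\begin{lem}%
  \label{lem:raise}
  Let $y$ be an antichain and $P$ stable for $(y, t)$. There are $N \in \NN$ and a functional $b \mapsto \tilde{b}$ from tests on $P$ to tests on $P$ such that, for all $n \geq N$, if $b$ has value $i$ below $y_n$ then $\tilde{b}$ has value $i$ below $y_n \oplus t$.
\end{lem}

\begin{proof}
  By category, one map $\beta$ witnesses $A_S \land B_S \vdash K(y, S)$ as in~\eqref{eq:K} for all $S$ in a set $Z$ dense in some $[\tau] \cap 2^\NN$. Let $N = |\tau|$. From $q \in P$ compute a list $c_q$ with $c_q\langle b' \oplus z' \rangle = b'\langle q \rangle$. It is a test on every~$A'_S$. Given a test $b$ on $P$, search for a string $\sigma$ such that
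  \begin{equation}%
    \label{eq:raise}
    \beta(b \oplus z, c_q \oplus z)
  \end{equation}
  converges having read only the prefix $\sigma$ of~$z$, and let $\tilde{b}\langle q \rangle$ be the result. The search terminates: if $z$ is below no $y_n$, then $b \oplus z \in A_S$ and $c_q \oplus z \in B_S$ for all $S$, by~\eqref{eq:implication}.

  Suppose $n \geq N$, the test $b$ has value $i$ below $y_n$, and $q \Tleq y_n \oplus t$. Choose $S \in Z$ with $S(n) = i$. If $b' \oplus z' \in A'_S$ is below $y_n$ then $b' \oplus z' \oplus q \Tleq y_n \oplus t$, so $b'\langle q \rangle = i$. Thus $c_q$, as a test on $A'_S$, has value $i$ below~$y_n$. Let $b^*$ and $c^*$ be truncations of $b$ and $c_q$ which retain everything read by the computation found in~\eqref{eq:raise}, and take $z \in [\sigma]$ with $z \Tequiv y_n$. This $z$ is below no other $y_m$, so $b^* \oplus z \in A_S$ and $c^* \oplus z \in B_S$. Both are below $y_n$, hence $\tilde{b}\langle q \rangle = \beta(b^* \oplus z, c^* \oplus z) = S(n) = i$.
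\end{proof}

\begin{lem}%
  \label{lem:stable}
  If $y$ is independent over $t$ and $p_n \Tequiv y_n$ for all $n$, then $P = \set{p_n \such n \in \NN}$ is stable for $(y, t)$.
\end{lem}

\begin{proof}
  Given $b \oplus z \in A_S$ and $c \oplus z' \in B_S$, search for $\sigma$ such that $c\langle b \oplus w \rangle$ converges having read only the prefix $\sigma$ of~$w$, and output the result. The search terminates because $b \oplus w \in A'_S$ whenever $w$ is below no $y_n \oplus t$.

  To verify~\eqref{eq:K}, suppose both inputs are below~$y_n$. Then $b\langle p_n \rangle = S(n)$. Take $w \in [\sigma]$ with $w \Tequiv y_n$. By independence, $b \oplus w \oplus p_l \Tleq y_m \oplus t$ only if $l = m = n$, so $b \oplus w \in A'_S$. Since $b \oplus w$ and $c \oplus z'$ are below $y_n$, we get $c\langle b \oplus w \rangle = S(n)$.
\end{proof}

\subsection{Turing degrees}

Over the computable ideal the next proposition also follows from~\cite{openai}. We give a direct proof which works over every countable ideal. Its alternating recursion is modelled on the effective successor structures of degree theory, see~\cite{shore}. A recursion followed by cone avoidance is also the plan of~\cite{openai}. Here the required uniformity comes from \autoref{lem:raise}.

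\begin{prop}%
  \label{prop:singletons}
  The singletons $\set{x}$, for $x \in \AA$, are recoverable. Hence $\effAA$ is definable.
\end{prop}

\begin{proof}
  A real is equivalent to its graph, so it suffices to treat $S \in 2^\NN$. A \defemph{ladder for $S$ below $e$} consists of reals $t_0, t_1, y_0, y_1, \ldots$, each computable from $e$, and truth values $P_0, P_1$. Writing $y^j = (y_{2m+j})_m$, we require for $j \in \set{0, 1}$ and all $n \equiv j \pmod 2$ that:
  \begin{enumerate}[(i)]
  \item $y^j$ is an antichain, $\set{y_n} \vdash P_j$, and $y_n \Tleq y_{n+1} \oplus t_j$,
  \item $P_j \land \set{t_j} \vdash P_{1-j}$, and $P_{1-j}$ is stable for $(y^{1-j}, t_j)$,
  \item $P_0 \vdash K(y^0, S)$.
  \end{enumerate}
  By \autoref{prop:coding}, the existence of a ladder is a definable relation between $S$ and the Turing degree of~$e$. We claim that the degree of $S$ is the greatest lower bound of those $e$ below which there is a ladder for~$S$.

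  First, a ladder gives $S \Tleq e$. Let $\Theta_j$ be the reduction in~(ii). For a test $b$ on $P_{1-j}$ let $\tilde{b}$ be as in \autoref{lem:raise}. From $b$ and $t_j$ we compute a test $b^-$ on $P_j$ with
  \begin{equation*}
    b^-\langle p \rangle = \tilde{b}\langle \Theta_j(p \oplus t_j) \rangle.
  \end{equation*}
  If $n \equiv j$ and $p \in P_j$ is below $y_n$, then $\Theta_j(p \oplus t_j) \Tleq y_{n+1} \oplus t_j$. So there is $N$ such that for all $n \geq 2N$, with $j \equiv n$, if $b$ has value $i$ below $y_{n+1}$ then $b^-$ has value $i$ below~$y_n$. Fix $p \in P_0$ below $y_{2N}$. By~(iii) there is a computable test on $P_0$ which has value $S(m)$ below $y_{2m}$ for every~$m$. For $m \geq N$, apply $b \mapsto b^-$ to it $2(m - N)$ times and evaluate the result at~$p$. This computes $S(m)$ from $t_0 \oplus t_1 \oplus p$, uniformly in~$m$.

  Second, there is a ladder below $S \oplus y$ for comeagre many $y \in (2^\NN)^\NN$. Let $d_j$ be the sequence of the digitwise sums $y_n + y_{n+1}$ modulo $2$, for $n \equiv j$, and put
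  \begin{equation*}
    t_j = S \oplus d_j,
    \qquad
    P_j = \set{n \cat S(\lfloor n/2 \rfloor) \cat y_n \such n \equiv j}.
  \end{equation*}
  Each map $y \mapsto (y^{1-j}, d_j)$ is a homeomorphism onto $(2^\NN)^\NN \times (2^\NN)^\NN$. As in \autoref{lem:category}(3), it follows that $y^{1-j}$ is independent over $t_j$ for comeagre many~$y$. For these $y$ stability holds by \autoref{lem:stable}, and the other requirements are immediate. By \autoref{lem:category}(3), every real below all these $S \oplus y$ is below~$S$, which proves the claim.

  Finally, $x \in \effAA$ precisely when $\set{x} \equiv \one$.
\end{proof}

We can now interpret the sort $\pow{\AA}$. By Mycielski's theorem~\cite[19.1]{kechris}, for every comeagre binary relation on $\AA$ there is a Cantor set whose distinct elements are all related. So there is a continuous injection $\alpha : \AA \to \AA$ with pairwise Turing incomparable values. Any such $\alpha$ is coded by a real. Let a pair $(\alpha, P)$ code the set $\set{x \such \set{\alpha(x)} \vdash P}$. Membership is definable by \autoref{prop:singletons}, and every $X \subseteq \AA$ is coded by $(\alpha, \alpha(X))$. Thus $(\Ar_3, \effAA)$ is interpreted in~$\MM$.

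\subsection{Arbitrary truth values}

\begin{prop}%
  \label{prop:antichains}
  The truth values $D(y)$, for antichains $y$, are recoverable.
\end{prop}

\begin{proof}
  We apply \autoref{lem:criterion} in $\MM$ to $u = D(y)$ and $I = \set{p \such p \Tleq y_n \text{ for some } n}$.

  Call $P$ \defemph{tame} when $P \vdash \set{y_n} \lor \set{z \such z \nTleq y_n}$ for every~$n$. On an element $p \in P$ with $p \Tleq y_m$, the $n$-th of these reductions takes the left branch precisely when $n = m$. In particular, $p$ computes $y_m$ and is below no other~$y_n$. Let $\cA$ consist of the tame $P$ such that $\set{y_n} \vdash P$ for all~$n$. It contains $D(y)$.

  Call $t = D(r)$ \defemph{sparse} when the relation $r_j \Tleq y_n$ between $j$ and $n$ is a partial bijection. Let $s_n$ be the element of $t$ below $y_n$, if there is one. Fix a coding of strings by numbers. Let $\Gamma(s, x)$ be $1$ if the string coded by $x(s(0))$ is a prefix of $s$, and $0$ otherwise. Put $S_x(n) = \Gamma(s_n, x)$, or $S_x(n) = 0$ if $s_n$ does not exist. Say that $P$ \defemph{resembles} $t$ when $P$ is tame, $s_n$ exists whenever $\set{y_n} \vdash P$, and
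  \begin{equation}%
    \label{eq:resemble}
    P \land \set{x} \vdash K(y \oplus x, S_x)
    \qquad\text{for comeagre many } x.
  \end{equation}
  Let $\cJ(X)$ consist of the $\set{y_n}$ with $\set{y_n} \vdash X$, and of the truth values which resemble a sparse $t$ with $t \vdash X$. By \autoref{prop:singletons}, $\cA$ and $\cJ(X)$ are definable from $y$ and~$X$. It remains to verify the two hypotheses of the criterion.

  For (a), let $X \in \cA$ and $X \nvdash Q$. We need a member of $\cJ(X)$ which is below $X$ but not below~$Q$, so we may assume that $\set{y_n} \vdash Q$ for all~$n$. For finite $F \subseteq \NN$ let $X_F$ consist of the elements of $X$ which are below no $y_n$ with $n \in F$. Running the tameness reductions for $n \in F$ on $p \in X$, we either obtain some $y_n$ with $n \in F$, or learn that $p \in X_F$. Hence $X_F \nvdash Q$.

  List the functionals as $\Phi_j$ and choose $r_j \in X$ recursively. Let $F$ be the finite set of those $n$ for which an earlier $r_{j'}$ is below $y_n$, and pick $r_j \in X_F$ such that $\Phi_j(j \cat r_j)$ is undefined or not in~$Q$. Then $t = D(r)$ is sparse, $t \vdash X$ and $t \nvdash Q$. It is tame because $X$ is. For comeagre many $x$, an element of $t$ is below $y_n \oplus x$ only if it is below~$y_n$, and then $\Gamma$ witnesses~\eqref{eq:resemble} for $P = t$. So $t$ resembles itself and belongs to $\cJ(X)$.

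  For (b) we take $Y = X$. It suffices to show that $P \cap I \vdash t$ whenever $P$ resembles~$t$. By category and~\eqref{eq:K} there are a computable $\beta$ and a set $Z$, dense in some $[\tau]$, such that
  \begin{equation*}
    \beta(p, x) = \Gamma(s_n, x)
    \qquad\text{whenever $x \in Z$, $p \in P$ and $p \Tleq y_n$.}
  \end{equation*}
  Given $p \in P$ below an unknown $y_n$, we compute $s_n$ as follows. There are finitely many $m$ with $s_m(0) < |\tau|$. The tameness reductions tell us whether $n$ is one of them, and if so they give us $n$ and $y_n$, from which a fixed functional computes~$s_n$.

  Otherwise, search for pairs of strings $\rho, \rho' \supseteq \tau$ of equal length, differing at exactly one position $j$, such that $\beta(p, \rho) = 1$ and $\beta(p, \rho') = 0$. Since $\Gamma(s_n, x)$ is a non-constant function of the digit $x(s_n(0))$ alone, density of $Z$ implies that $j = s_n(0)$ and that $\rho(j)$ codes a prefix of~$s_n$. Every prefix is found in this way. Indeed, start with two extensions of $\tau$ that differ only at $s_n(0)$, where they code the given prefix and a non-prefix. Append the same digits to both until $\beta(p, {-})$ converges on the first, and then until it converges on the second. So the search enumerates precisely the prefixes of~$s_n$.
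\end{proof}

\begin{prop}%
  \label{prop:truth-values}
  All truth values are recoverable.
\end{prop}

\begin{proof}
  By \autoref{lem:samples}, a truth value $X$ is the supremum of the $D(r)$ with $r \in X^\NN$, so it suffices to recover these. For a sequence of reals $x$ let $r + x$ be the digitwise sum. It is an antichain whenever $x$ is independent over~$r$. We claim that $D(r)$ is the greatest $P$ such that
  \begin{equation*}
    P \land \set{x} \vdash D(r + x)
    \qquad\text{whenever $r + x$ is an antichain,}
  \end{equation*}
  which is a definable condition by \autoref{prop:antichains}. Clearly $D(r)$ satisfies it. If $P$ does, then subtraction gives $P \land \set{x} \vdash D(r)$ for comeagre many~$x$, and $P \vdash D(r)$ follows by category and search.
\end{proof}

\section{Recovering the Weihrauch degrees}%
\label{sec:weihrauch}

In this section $L$ is $\WW$ or $\EE$, and all predicates are predicates of~$L$. By \autoref{prop:one} the definitions of \autoref{sec:truth-values} are available in~$L$.

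\subsection{Rectangles}

\begin{prop}%
  \label{prop:rectangles}
  The rectangles are recoverable.
\end{prop}

\begin{proof}
  Put $f \times P = \set{(r \oplus p, \theta) \such (r, \theta) \in f,\ p \in P}$. We have $g \leq f \times P$ precisely when $g \leq f$ and $\support{g} \vdash P$. So $f \times P$ is the greatest $g \leq f$ with $g \sqcap \one \leq T_P$, and the operation is definable. Next, $f \times \theta \leq \one$ says that solutions of $f$ can be computed from names and elements of $\theta$, which is $f \leq \theta^\star$. So $\theta^\star$ is the greatest such~$f$. Finally, $[P, \theta] \equiv \theta^\star \times P$.
\end{proof}

In $\EE$ we can now interpret the sort $\pow{\pow{\AA}}$. With $\alpha$ as before and $X \subseteq \AA$, let $\theta_X$ be the image of $X \lor (\AA \setminus X)$ under~$\alpha$. Then $\theta_X \vdash \theta_{X'}$ implies $\theta_X \subseteq \theta_{X'}$, and hence $X = X'$. Let a pair $(\alpha, f)$ code the family $\set{X \such \theta_X^\star \leq f}$. Membership is definable by \autoref{prop:rectangles}, and every family $\mathcal{X}$ is coded by $f = \bigcup_{X \in \mathcal{X}} \theta_X^\star$. In both lattices we may therefore quantify over all predicates of~$L$.

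\subsection{Single-valued predicates}

We approximate a predicate by the rectangles below it. This amounts to viewing it as a monotone operator on truth values, cf.~\cite{kihara}, and looking at one argument at a time. The uniformity lost in doing so is restored by \autoref{lem:criterion}.

\begin{prop}%
  \label{prop:single-valued}
  The discrete predicates whose solution sets have at most one element are recoverable.
\end{prop}

\begin{proof}
  Let $u$ be such a predicate, and $I$ the countable set of reals computable from one of its names. We apply \autoref{lem:criterion} with $\cA = L$. Let $h \in \cJ(X)$ when there is a sample $t$ of $X$ such that every rectangle below $h$ is below~$t$. This is definable by \autoref{prop:rectangles}, since comparing a rectangle with $t$ is a matter of arithmetic. Hypothesis~(a) holds by \autoref{lem:samples}. For~(b), put
  \begin{equation*}
    X_w = \set{(r, \xi \land C(w)) \such (r, \xi) \in X}.
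  \end{equation*}

  Let $h \in \cJ(X)$ be witnessed by $t = \set{(n \cat r_n, \xi_n) \such n \in \NN}$. Choose a real $a$ which computes every element of $I$, and every element of a countable dense subset of $\xi_n$ for each $n$ with $r_n \in I$. Let $w = (g_j)$ be independent over~$a$. We claim that $h \res I \leq X_w$. By \autoref{lem:samples} it suffices to show $d \leq X_w$ for each sample $d = \set{(j \cat q_j, \theta_j) \such j \in \NN}$ of $h \res I$. Define
  \begin{align*}
    P &= \set{(j \cat q_j) \oplus z \such j \in \NN,\ z \in C(g_j)}, \\
    \theta &= \set{(j \cat s) \oplus z \such j \in \NN,\ s \in \theta_j,\ z \in C(g_j)}.
  \end{align*}
  Then $[P, \theta] \leq d \leq h$, so $[P, \theta] \leq t$, say by $\Phi$ and~$\Psi$. From $p = j \cat q_j$ we compute by search a string $\rho$ and a name $n \cat r_n$ such that $\Phi(p \oplus z) = n \cat r_n$ for all $z \in C(g_j) \cap [\rho]$. In particular $r_n \in I$. For such $z$ and any $s \in \xi_n$ we have
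  \begin{equation*}
    \Psi(p \oplus z, s) = (j' \cat s') \oplus z' \in \theta.
  \end{equation*}
  We show that $j' = j$. By continuity, $j'$ does not change when we replace $z$ by a nearby real of the same degree as $g_j$, and $s$ by a nearby element of $\xi_n$ computable from~$a$. The new output is computable from $a \oplus g_j$, and it computes $g_{j'}$ because it lies in~$\theta$. Independence gives $j' = j$, hence $s' \in \theta_j$. So we reduce $d$ to $X_w$ by sending $p$ to the instance $(r_n, \xi_n \land C(w))$, and a solution $s \oplus z$ of it to the component $s'$ of $\Psi(p \oplus (\rho \cat z), s)$. This proves the claim.

  If $L = \EE$ let $Y = \bigcup_{w \in \AA} X_w$. If $L = \WW$ then $X \res I$ has only countably many instances, so $a$ and $w$ can be chosen independently of $h$ and~$t$, and we let $Y = X_w$. In both cases $Y$ is a predicate of $L$, and $h \res I \leq Y$ for all $h \in \cJ(X)$.

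  It remains to show that $u \leq Y$ implies $u \leq X$. Let $\Phi, \Psi$ witness the former. For each $(q, \eta) \in u$ there are $(\Phi(q), \xi) \in X$ and $w$ such that $\Psi(q, s \oplus z) \in \eta$ for all $s \in \xi$ and $z \in C(w)$. As $\eta$ has at most one element, the value does not depend on~$z$, so by search it is uniformly computable from $q$ and~$s$.
\end{proof}

\subsection{Arbitrary solution sets}

For a discrete predicate $k = \set{(n \cat r_n, \theta_n) \such n \in \NN}$ and $x \in \AA$ put
\begin{equation*}
  k^x = \set{(n \cat r_n, x(n) \cat \theta_n) \such n \in \NN}.
\end{equation*}
Call a triple $(k, a, x)$ \defemph{suitable} when the real $a$ computes the sequence $(r_n)$ and every element of every $\theta_n$, and $x$ extends no partial $a$-computable function with infinite domain. If all $\theta_n$ are countable then there is an $a$ for which comeagre many $x$ give a suitable triple.

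\begin{lem}%
  \label{lem:suitable}
  The predicates $k^x$, for suitable $(k, a, x)$, are recoverable.
\end{lem}

\begin{proof}
  A \defemph{selection} of $k^x$ is obtained by shrinking each non-empty solution set to one of its elements. Let $H \subseteq L$ be the set of common lower bounds of all selections. It is definable by \autoref{prop:single-valued}, and it contains~$k^x$. We claim that $k^x$ is the least degree $b$ such that:
  \begin{enumerate}[(i)]
  \item each single instance of $k^x$ reduces to $b$, and
  \item $h \leq b \sqcup \set{a}^\star$ for every $h \in H$.
  \end{enumerate}
  These conditions are definable by \autoref{prop:rectangles}.

  Clearly $k^x$ satisfies (i). For (ii), let $h \in H$. The selections form a product of countable discrete spaces. By category, one reduction from $h$ works for a set of selections which is dense in a basic open set, say the one fixing the choices at the indices in a finite set~$F$. On instances of $h$ sent to an index $n \notin F$ it works for every solution of the $n$-th instance of~$k^x$. On the others it works for one of finitely many fixed solutions, each computable from~$a$. Hence $h \leq k^x \sqcup \set{a}^\star$.

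  Conversely, if $b$ satisfies (i) and (ii) then $k^x \leq b \sqcup \set{a}^\star$. Let $E$ be the set of $n$ for which the reduction sends $n \cat r_n$ to $\set{a}^\star$. Then $a$ computes $E$ and the restriction of $x$ to~$E$, so $E$ is finite. By (i) we can repair the reduction on $E$, and obtain $k^x \leq b$.
\end{proof}

\begin{prop}%
  \label{prop:discrete}
  All discrete predicates are recoverable.
\end{prop}

\begin{proof}
  Let $k$ be discrete. By \autoref{lem:suitable} it suffices to show that $k$ is the infimum of the predicates $l^x$, where $l$ is obtained from $k$ by shrinking the solution sets and $(l, a, x)$ is suitable for some~$a$. All of them are above~$k$.

  Suppose $h \not\leq k$. Each pair of functionals either fails to map $\support{h}$ into $\support{k}$, or fails on a particular solution of an instance of~$k$. Keep one such solution for each pair of the second kind, and one element of each non-empty solution set. This gives $l$ with countable solution sets and $h \not\leq l$. If $h \leq l^x$ held for comeagre many $x$, then by category one reduction would work for a set of $x$ dense in some~$[\tau]$. Its correctness on a given instance of $h$ depends on only one digit of $x$, so it would work for $x = \tau \cat 0 \cat 0 \cdots$ too, and give $h \leq l$. Hence $h \not\leq l^x$ for some suitable $(l, a, x)$.
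\end{proof}

\subsection{Biinterpretability}

\begin{proof}[Proof of \autoref{thm:main}]
  The predicates of $\MM$ and $\WW$ are coded by sets of reals, and those of $\EE$ by sets of sets of reals. Reducibility is evidently definable in $(\Ar_3, \effAA)$ and $(\Ar_4, \effAA)$, respectively. We have interpreted these structures in the corresponding lattices. The map from predicates to degrees is definable in $\MM$ by \autoref{prop:truth-values}. In $\WW$ and $\EE$ it takes a predicate to the supremum of the degrees of its samples, by \autoref{lem:samples}, so it is definable by \autoref{prop:discrete}. None of the formulas depends on~$\effAA$.
\end{proof}

\begin{proof}[Proof of \autoref{cor:main}]
  An isomorphism $\pi$ between the lattices $L$ over two ideals induces an isomorphism between the interpreted structures. The standard models $\Ar_3$ and $\Ar_4$ are rigid, so the induced isomorphism is the identity and the ideals coincide. Since $\pi$ commutes with the definable surjection from predicates to degrees, it is the identity as well. This proves (1) and~(2). For (3), translate formulas along the two interpretations and the map from predicates to degrees. For (4), the computable ideal is definable in arithmetic, so the translations give one-one reductions between the two theories, and Myhill's isomorphism theorem applies.
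\end{proof}

\section{Examples}%
\label{sec:examples}

\subsection{Definable degrees and operations}

We specialize to Kleene-Vesley realizability and apply \autoref{cor:main}(3).

In $\EE$, having a modest representative is a property expressible in fourth-order arithmetic, and so is having an ordinary one. Thus Bauer's copy of the Weihrauch lattice in the instance degrees is first-order definable from the order. The same goes for his two embeddings of the truth values, and for each of the degrees $\mathsf{LEM}$, $\mathsf{WLEM}$, $\mathsf{LPO}$ and $\mathsf{CT}$, whose representatives are written out in~\cite{bauer}.

In $\WW$, the product, the compositional product, and the finite and countable parallelizations~\cite{bgp} are degree-invariant operations given by formulas of third-order arithmetic, so they are definable. Pauly~\cite{pauly} asked whether parallelization is definable from the order and the other algebraic operations. The order alone suffices. The totalizing jump is definable for the same reason, which answers the second part of~\cite[Open Question~6.2]{jump}. So are individual degrees such as $\mathsf{LPO}$, $\lim$, weak K\H{o}nig's lemma and Ramsey's theorem for pairs.

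\subsection{A model whose instance degrees are not rigid}

Rigidity cannot be extended to all relative realizability models.

\begin{prop}
  There is a pca with an elementary sub-pca over which the symmetric group of $\NN$ acts faithfully by automorphisms on the truth values, on the ordinary Weihrauch degrees, and on the extended ones.
\end{prop}

\begin{proof}
  Take the closed $\lambda$-terms with inert constants $c_0, c_1, \ldots$, modulo $\beta$-equality, and the sub-pca represented by the terms without constants. A permutation of the constants induces an automorphism of the pca which fixes the sub-pca pointwise. It therefore preserves reductions, and acts on all three lattices.

  A reduction $T_{\set{c_i}} \leq T_{\set{c_j}}$ requires a term $M$ without constants such that $M \, c_i =_\beta c_j$. By the Church--Rosser theorem $M \, c_i$ then reduces to $c_j$. Reduction creates no constants, so $i = j$. The degrees $T_{\set{c_i}}$ are thus distinct, and the action is faithful.
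\end{proof}

Our proof uses both the countability of $\effAA$ and the presence of generic reals outside it. It does not decide whether the lattices are rigid in the effective topos, or over uncountable Turing ideals, such as the ideal $\effAA = \AA$ which gives continuous Weihrauch reducibility.

\begin{thebibliography}{ALM{$^+$}24}

\bibitem[ALM{$^+$}24]{jump}
U.~Andrews, S.~Lempp, A.~Marcone, J.~S. Miller, and M.~Valenti.
A jump operator on the Weihrauch degrees.
arXiv:2402.13163, 2024.

\bibitem[Bau22]{bauer}
A.~Bauer.
Instance reducibility and Weihrauch degrees.
\emph{Logical Methods in Computer Science}, 18(3):20, 2022.

\bibitem[BGP21]{bgp}
V.~Brattka, G.~Gherardi, and A.~Pauly.
Weihrauch complexity in computable analysis.
In \emph{Handbook of Computability and Complexity in Analysis}. Springer, 2021. arXiv:1707.03202.

\bibitem[Dym76]{dyment}
E.~Z. Dyment.
Certain properties of the Medvedev lattice.
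\emph{Matematicheskii Sbornik}, 101(143):360--379, 1976.

\bibitem[Kec95]{kechris}
A.~S. Kechris.
\emph{Classical Descriptive Set Theory}.
Springer, 1995.

\bibitem[Kih22]{kihara}
T.~Kihara.
Rethinking the notion of oracle.
arXiv:2202.00188, 2022.

\bibitem[LMP{$^+$}23]{lmpsv}
S.~Lempp, J.~S. Miller, A.~Pauly, M.~I. Soskova, and M.~Valenti.
Minimal covers in the Weihrauch degrees.
arXiv:2311.12676, 2023.

\bibitem[LNS09]{lns}
A.~Lewis, A.~Nies, and A.~Sorbi.
The first order theories of the Medvedev and Muchnik lattices.
In \emph{Mathematical Theory and Computational Practice (CiE 2009)}, pages 324--331. Springer, 2009.

\bibitem[Ope26]{openai}
OpenAI.
Rigidity of the Turing degrees.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Pau20]{pauly}
A.~Pauly.
An update on Weihrauch complexity, and some open questions.
arXiv:2008.11168, 2020.

\bibitem[Sha11]{shafer}
P.~Shafer.
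Coding true arithmetic in the Medvedev and Muchnik degrees.
\emph{Journal of Symbolic Logic}, 76(1):267--288, 2011.

\bibitem[Sho07]{shore}
R.~A. Shore.
Direct and local definitions of the Turing jump.
\emph{Journal of Mathematical Logic}, 7(2):229--262, 2007.

\bibitem[SW86]{sw86}
T.~A. Slaman and W.~H. Woodin.
Definability in the Turing degrees.
\emph{Illinois Journal of Mathematics}, 30(2):320--334, 1986.

\bibitem[SW05]{sw05}
T.~A. Slaman and W.~H. Woodin.
Definability in degree structures.
Manuscript, 2005.

\end{thebibliography}

\end{document}
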